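\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\p{\partial}
\def\C{\mathbb{C}}
\def\ve{\varepsilon}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}

\begin{document}
\title[Complex Monge-Amp\`ere equations at the critical exponent]{Regularity of complex Monge-Amp\`ere equations at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study plurisubharmonic solutions of $\log\det(u_{i\bar j})=F$ whose Laplacian lies in the critical space $L^{n(n-1)}$. We prove that they are locally $W^{2,p}$ for all finite $p$ when $F$ is continuous, and locally $C^{2,\alpha}$ when $F$ is $C^\alpha$. In the second case $\Delta u$ is bounded in the interior by an exponential of $\int(\Delta u)^{n(n-1)}$. The same regularity holds at the endpoint of the H\"older scale; in particular, $C^1$ solutions in $\C^2$ with smooth $F$ are smooth. A family of entire solutions of Pogorelov type shows that both the exponent and the exponential bound are optimal.
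\end{abstract}

\thanks{MSC: 32W20, 35J96, 35B65}
\maketitle

\section{Introduction}
This paper concerns plurisubharmonic solutions of
\begin{equation}\label{cma}
\log\det(u_{i\bar j})=F
\end{equation}
in a bounded domain $\Omega\subset\C^n$, $n\geq2$. Throughout,
\[
u_{i\bar j}=\frac{\p^2u}{\p z_i\p\bar z_j},\qquad \Delta u=\sum_k u_{k\bar k},\qquad P=n(n-1).
\]
We write $\MA(u)$ for the Bedford-Taylor measure, normalized to be $\det(u_{i\bar j})\,dV$ for smooth $u$. A \emph{generalized solution} of \eqref{cma} is a continuous plurisubharmonic function with $\MA(u)=e^FdV$.

The Dirichlet problem for \eqref{cma} was solved in the generalized sense by Bedford-Taylor \cite{BT76} and in the classical sense by Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS}. Local solutions, however, can be singular when $F$ is smooth. B\l ocki's example \cite{Blocki99} has $\Delta u\in L^p$ for every $p<P$. One therefore asks how much integrability of $\Delta u$, and how much regularity of $F$, will exclude singularities. W. He \cite{He} bounded $\Delta u$ in the interior when $\Delta u\in L^p$ with $p>n^2$ and $F$ is Lipschitz, and he suggested that $P$ is the true threshold.

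We assume only that $F$ is continuous:
\[
|F|\leq\Lambda,\qquad |F(x)-F(y)|\leq\omega(|x-y|),
\]
where $\omega$ is nondecreasing and $\omega(0+)=0$. Our main result includes the exponent $P$ itself.

\begin{theo}\label{T-1}
Let $u$ be plurisubharmonic in $\Omega$ with $\Delta u\in L^P(\Omega)$, and suppose that \eqref{cma} holds almost everywhere. Put $J=\int_\Omega(\Delta u)^P$ and let $\Omega'\subset\subset\Omega$.
\begin{enumerate}
\item[(a)] For every $p\in(1,\infty)$ we have $u\in W^{2,p}_{loc}(\Omega)$ and
\[
\|\Delta u\|_{L^p(\Omega')}\leq Ce^{CJ},\qquad C=C(n,p,\Lambda,\omega,\Omega,\Omega').
\]
\item[(b)] If $\int_0^1\sqrt{\omega(r)}\,\frac{dr}{r}<\infty$, for instance if $F$ is H\"older continuous, then
\[
\sup_{\Omega'}\Delta u\leq Ce^{CJ},\qquad C=C(n,\Lambda,\omega,\Omega,\Omega').
\]
\item[(c)] If $F\in C^\alpha$ with $0<\alpha<1$, then $u\in C^{2,\alpha}_{loc}(\Omega)$. If $F$ is Lipschitz, then $u\in W^{3,p}_{loc}(\Omega)$ for every finite $p$. If $F$ is smooth, so is $u$.
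\end{enumerate}
\end{theo}

\begin{rmk}
B\l ocki-Dinew \cite{BD} proved interior regularity for $p>P$ and $F\in C^{1,1}$. For $F\in C^\alpha$, Li-Li-Zhang \cite{LLZ} treated $C^{1,\beta}$ solutions with $\beta$ close to $1$; see also Li-Wang-Zheng \cite{LWZ}. Deng-Hu-Huang-Liu-Sheng-Zhang \cite{DHHLSZ} recently reached every $\beta>1-2/n$. By Sobolev embedding their theorem covers $\Delta u\in L^p$ for $p>n^2$. For continuous $F$, Cheng-Xu \cite{CX} obtained $W^{2,p}$ estimates for solutions that are uniformly close to a smooth one. To our knowledge the case $p=P$ was open even for $F=0$, and the range $P\leq p\leq n^2$ was open for Lipschitz $F$.
\end{rmk}

For the real equation, the $W^{2,p}$ and $C^{2,\alpha}$ estimates of Caffarelli \cite{Caf} apply to strictly convex solutions. Urbas \cite{Urbas} proved strict convexity above the critical Sobolev exponent, and Collins-Mooney \cite{CM} proved it at that exponent. In the complex case, \cite{CM} shows that the zero set of a nonnegative $W^{2,P}$ solution contains no analytic curve, but no regularity is deduced. Lyu \cite{Lyu} has extended the real theory, including the Sobolev endpoint and the square-root Dini condition, to $k$-Hessian equations. Theorem \ref{T-1} is a complex counterpart of these results. We do not know whether the ordinary Dini condition suffices in (b).

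The proof also gives a gap theorem on the weak $L^P$ scale and on the H\"older scale. Let $S_ru(x)$ denote the mean of $u$ over $\p B_r(x)$.

\begin{theo}\label{T-2}
There is $\delta=\delta(n)>0$ with the following property. Let $u$ be a generalized solution of \eqref{cma} in $B_4$, with $F$ continuous and $|F|\leq\delta$. Assume one of the following:
\begin{enumerate}
\item[(i)] $\Delta u\in L^1_{loc}$ and $\displaystyle\limsup_{t\to\infty}\,t^P\,|\{\Delta u>t\}|<\delta$;
\item[(ii)] $\displaystyle\limsup_{r\to0}\,\sup_{B_2}\,r^{2/n-2}(S_ru-u)<\delta$.
\end{enumerate}
Then $u$ satisfies the hypotheses of Theorem \ref{T-1} in $B_{1/2}$.
\end{theo}

By rescaling, the regularity assertions of Theorem \ref{T-1} hold for any generalized solution such that $\Delta u$ is locally in a Lorentz space $L^{P,r}$ with $r<\infty$, or such that $\nabla u$ has modulus of continuity $o(r^{1-2/n})$. This gives the endpoint of \cite{DHHLSZ}. For $n=2$ it says that every $C^1$ solution with $F\in C^\alpha$ is locally $C^{2,\alpha}$.

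Our last result shows that these statements are sharp. Write $z=(z_1,z')$.

\begin{theo}\label{T-3}
For $0<\ve\leq1/2$ there are smooth plurisubharmonic solutions $u^\ve$ of $\det(u_{i\bar j})=1$ in $\C^n$ such that
\[
\Delta u^\ve(0)\geq\ve^{-1/(n-1)},\qquad \int_{B_1}(\Delta u^\ve)^P\leq C(n)\log\frac1\ve .
\]
As $\ve\to0$ they converge locally uniformly to the generalized solution
\[
u^0=\Big(\frac n{n-1}\Big)^{1+1/n}\Big(1+\frac{n-1}2|z_1|^2\Big)^{2/n}|z'|^{2-2/n}.
\]
\end{theo}

\begin{rmk}
Thus the bound in Theorem \ref{T-1}(b) must grow exponentially in $J$. The limit $u^0$ is a constant-density form of B\l ocki's example. Its Laplacian is comparable to $|z'|^{-2/n}$ on bounded sets, so both upper limits in Theorem \ref{T-2} are finite for $u^0$, and smallness cannot be dropped. The family comes from Calabi's ansatz \cite{Calabi}, and for $n=2$ it gives the Eguchi-Hanson metrics. Smooth solutions with constant density and unbounded interior norms are also constructed in \cite{LWZ}.
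\end{rmk}

We work with the height $h_M$ of the envelope of the functions $u*\rho_s-Ms$ above $u$, where $\rho_s$ is a mollifier of radius $\sqrt s$. Envelopes of this kind go back to the Kiselman-Legendre transform of Demailly \cite{Dem}, and Lyu \cite{Lyu} uses almost the same one to prove $W^{2,1}$ regularity for real Hessian equations. Touching $u$ from below by a combination of two mollifications is the method of \cite{DHHLSZ}, see also \cite{HS}, and Lemma \ref{L-height} is a variant of their contact argument. It applies once $h_M$ is small compared with $M^{1-n}$.

The main new step is to reach that regime from $\Delta u\in L^P$. We show that the set where $h_M$ is large has small two-dimensional Hausdorff content. A sum of logarithmic potentials then keeps the contact point out of this set. It plays the role that a convex barrier plays at the real endpoint in \cite{Lyu}.

\section{Interior $C^2$ estimates}
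This section contains the proofs of Theorems \ref{T-1} and \ref{T-2}. Constants depend only on $n$ unless we say otherwise.

\subsection{Generalized solutions}
We use three standard facts.

\begin{enumerate}
\item[(P1)] (\cite{BT82}) Let $W$ be a bounded open set. Let $v,w\in C(\overline W)$ be plurisubharmonic in $W$ with $v\geq w$ on $\p W$. Then $\int_{\{v<w\}}\MA(w)\leq\int_{\{v<w\}}\MA(v)$. If $\MA(v)\leq\MA(w)$, then $v\geq w$.
\item[(P2)] (\cite{EGZ,GLZ}) For a continuous function $v$ on an open set and a constant $a$, the following are equivalent:
\begin{itemize}
\item $v$ is plurisubharmonic and $\MA(v)\geq e^adV$;
\item every $C^2$ function touching $v$ from above at a point has, at that point, a positive complex Hessian with $\log\det\geq a$;
\item $\tr(Q\,(v_{i\bar j}))\geq ne^{a/n}$ in distributions, for each constant positive Hermitian matrix $Q$ with $\det Q=1$.
\end{itemize}
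\item[(P3)] Let $u$ be a generalized solution with $F$ continuous. If $\Phi\in C^2$ touches $u$ from below at $x$ and $(\Phi_{i\bar j}(x))>0$, then $\log\det(\Phi_{i\bar j}(x))\leq F(x)$.
\end{enumerate}
Fact (P3) follows by applying (P1) to $u$ and $\Phi+\ve(r^2/2-|z-x|^2)$ on a small ball $B_r(x)$. The last condition in (P2) shows that every average of the matrix-valued measure $(u_{i\bar j})$ against a continuous probability density, over a ball on which $F\geq a$, is positive with $\log\det\geq a$.

When $n=2$, Sobolev embedding does not make the solution in Theorem \ref{T-1} continuous. The next lemma deals with this point.

\begin{lem}\label{L-cont}
Let $F$ be continuous and let $u\in W^{2,n}_{loc}$ be plurisubharmonic. Then \eqref{cma} holds almost everywhere if and only if $u$ is a generalized solution.
\end{lem}
\begin{proof}
The standard mollifications $u_\ve$ decrease to $u$, and $\det((u_\ve)_{i\bar j})\to\det(u_{i\bar j})$ in $L^1_{loc}$. If $u$ is continuous, the convergence theorem of \cite{BT82} therefore gives $\MA(u)=\det(u_{i\bar j})dV$. It remains to prove continuity when \eqref{cma} holds almost everywhere.

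By Fubini's theorem, each point is the center of a ball $B$ such that a sequence of the $u_\ve$ converges in $W^{2,n}(\p B)$. Since $\dim\p B<2n$, it converges uniformly on $\p B$, say to $\varphi$. By \cite{BT76} there are plurisubharmonic $v,v_\ve\in C(\overline B)$ with boundary values $\varphi$ and $0$ such that
\[
\MA(v)=e^FdV,\qquad\MA(v_\ve)=\big|\det((u_\ve)_{i\bar j})-e^F\big|\,dV .
\]
Superadditivity of $\MA$ and (P1) give $|u_\ve-v|\leq|v_\ve|+\max_{\p B}|u_\ve-\varphi|$. B\l ocki's inequality \cite{Blocki93} states that $\int_B|v_\ve|^n\leq C(B)\int_B\MA(v_\ve)$, and the right side tends to zero. So $u=v$ almost everywhere in $B$. Both functions are plurisubharmonic, hence they agree everywhere in $B$.
\end{proof}

\subsection{Envelopes of mollifications}
Until \S\ref{S-proofs}, $u$ is a generalized solution in $B_4$, with $F$ continuous and $|F|\leq1$. Put $N=n+4$. For $s>0$ define three probability densities supported in $\overline B_{\sqrt s}$:
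\[
\rho^0_s(y)=\frac{(n+3)!}{6\pi^n}\,\frac{(s-|y|^2)_+^3}{s^{n+3}},\qquad
\rho^1_s=\frac N4\Big(1-\frac{|y|^2}s\Big)\rho^0_s,\qquad
\rho^2_s=\frac Nn\,\frac{|y|^2}s\,\rho^0_s .
\]
Direct differentiation gives $N\p_s\rho^0_s=\Delta\rho^1_s$ and $s\,\p_s\rho^1_s=N(\rho_s^0-\rho^1_s)$. For $x\in B_3$ and $0<s\leq1$ set
\[
U(x,s)=u*\rho^0_s(x),\qquad D(x,s)=U(x,s)-u(x),\qquad A^l(x,s)=\big(u_{i\bar j}*\rho^l_s(x)\big),
\]
and let $D(x,0)=0$. Then $U$ is $C^2$ with complex Hessian $A^0$, the function $D$ is continuous, and
\begin{equation}\label{E-id}
A^0=\frac4NA^1+\frac nNA^2,\qquad N\p_sD=\tr A^1,\qquad s\,\p_s^2D=\tr A^0-\tr A^1 .
\end{equation}
In particular $D$ is nondecreasing in $s$.

Let $M_*=1+\max_{\overline B_2}D(\cdot,1)$. For $M\geq M_*$ and $x\in\overline B_2$ define
\[
h_M(x)=\max_{0\leq s\leq1}\big(D(x,s)-Ms\big).
\]
This function is continuous in $x$ and nonincreasing in $M$, and $0\leq h_M\leq M_*$. If $h_M(x)>0$, every maximizer $s$ lies in $(0,1)$. The first and second derivative tests and \eqref{E-id} then give
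\begin{equation}\label{E-trace}
\tr A^1(x,s)=NM,\qquad \tr A^0(x,s)\leq NM .
\end{equation}
If $M<M'$, and $s,s'$ are maximizers for $h_M(x),h_{M'}(x)$, then testing each maximum with the other maximizer gives
\begin{equation}\label{E-mono}
s'\leq s,\qquad (M'-M)s'\leq h_M(x).
\end{equation}
Finally, let $V=\sup_{0<s\leq1}D(\cdot,s)/s$, so that $\{V>M\}=\{h_M>0\}$. By \eqref{E-id}, $D(\cdot,s)/s\to\Delta u/N$ in distributions as $s\to0$. Hence
\begin{equation}\label{E-V}
\|\Delta u\|_{L^p(B_{1/2})}\leq N\|V\|_{L^p(B_{1/2})},\qquad1<p\leq\infty,
\end{equation}
and if the right side is finite, the measure $\Delta u$ is a function in $B_{1/2}$.

The next lemma says that mixing the envelopes at two different levels produces a strict subsolution.

\begin{lem}\label{L-key}
There is $c_0\in(0,1)$ with the following property. Let $M\geq M_*$, $0<\kappa\leq1$, $0<\theta\leq1/2$, and put
\[
M'=(1+\kappa)M,\qquad G=(1-\theta)h_{M'}+\theta h_M .
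\]
Let $x\in B_2$ satisfy $h_{M'}(x)>0$, and let $s$ be a maximizer for $h_M(x)$. Suppose that
\begin{equation}\label{E-osc}
\osc_{B_{\sqrt s}(x)}F\leq c_0\theta\kappa^2 ,
\end{equation}
and let $\phi$ be a $C^2$ function with $(\phi_{i\bar j}(x))\leq c_0\theta\kappa^2M^{1-n}\Id$. Then $u+G-\phi$ is touched from below at $x$ by a $C^2$ function $\Phi$ with
\[
(\Phi_{i\bar j}(x))>0,\qquad\log\det(\Phi_{i\bar j}(x))\geq F(x)+c_0\theta\kappa^2 .
\]
In particular, $G-\phi$ does not have a local maximum at $x$.
\end{lem}
\begin{proof}
Let $s'$ be a maximizer for $h_{M'}(x)$. Then $0<s'\leq s$, and
\[
\Phi=(1-\theta)\big(U(\cdot,s')-M's'\big)+\theta\big(U(\cdot,s)-Ms\big)-\phi
\]
touches $u+G-\phi$ from below at $x$. Its complex Hessian there is $A-(\phi_{i\bar j})$, where $A=(1-\theta)A^0(x,s')+\theta A^0(x,s)$.

By \eqref{E-id}, $A$ is a convex combination $\sum t_lX_l$ of the four matrices $A^1,A^2$ evaluated at $(x,s)$ and $(x,s')$. Each satisfies $\log\det X_l\geq a:=\inf_{B_{\sqrt s}(x)}F$. Let $b_{l1},\dots,b_{ln}$ be the eigenvalues of $A^{-1}X_l$, and let $\psi(b)=b-1-\log b\geq0$. Since $\sum_{l,i}t_lb_{li}=n$,
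\[
\log\det A-\sum_lt_l\log\det X_l=\sum_{l,i}t_l\,\psi(b_{li})\geq\sum_lt_l\,\psi\Big(\frac{\tr X_l}{\tr A}\Big).
\]
The inequality holds because $\psi$ is convex and $\tr X_l/\tr A$ lies between the least and the greatest of the $b_{li}$. The matrices $A^1(x,s)$ and $A^1(x,s')$ have weights at least $4\theta/N$. By \eqref{E-trace} their traces are in the ratio $1:(1+\kappa)$. Moreover
\[
\min_{b>0}\big[\psi(b)+\psi((1+\kappa)b)\big]=-\log\Big(1-\frac{\kappa^2}{(2+\kappa)^2}\Big)\geq\frac{\kappa^2}9 .
\]
Therefore $\log\det A\geq a+4\theta\kappa^2/(9N)$.

We also have $\tr A\leq2NM$ by \eqref{E-trace}, and $\det A\geq e^{-1}$. Thus $A\geq e^{-1}(2NM)^{1-n}\Id$, and $(\phi_{i\bar j}(x))\leq\tau A$ with $\tau=e(2N)^{n-1}c_0\theta\kappa^2$. If $c_0$ is small, then $\tau\leq1/2$ and
\[
\log\det(\Phi_{i\bar j}(x))\geq F(x)-c_0\theta\kappa^2+\frac{4\theta\kappa^2}{9N}-2n\tau\geq F(x)+c_0\theta\kappa^2 .
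\]
If $G-\phi$ had a local maximum at $x$, then $\Phi-(G-\phi)(x)$ would touch $u$ from below at $x$, contrary to (P3).
\end{proof}

\subsection{Two ways of reducing the height}
The first way applies when the height is already small.

\begin{lem}\label{L-height}
Let $M,M',\kappa,\theta$ be as in Lemma \ref{L-key}. Suppose that $h_M\leq H$ on $B_d(x_0)\subset B_2$, and that \eqref{E-osc} holds at every point of this ball where $h_{M'}>0$. If
\[
HM^{n-1}\leq c_0\theta\kappa^2d^2,
\]
then $h_{M'}(x_0)\leq\theta H$.
\end{lem}
\begin{proof}
Take $\phi=H|x-x_0|^2/d^2$. By Lemma \ref{L-key}, the maximum of $G-\phi$ over $\overline B_d(x_0)$ is attained either on the boundary, where $G-\phi\leq0$, or at a zero of $h_{M'}$, where $G\leq\theta H$. Thus $h_{M'}(x_0)\leq G(x_0)\leq\theta H$.
\end{proof}

The second way puts no restriction on the size of $H$. Fix $\theta_0=2^{-n-1}/3$, and assume from now on that
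\begin{equation}\label{E-standing}
\osc_{B_4}F\leq c_0\theta_0 .
\end{equation}

\begin{lem}\label{L-content}
There is $c_1\in(0,1)$ with the following property. Let $M\geq M_*$ and $H>0$, and suppose that $h_M\leq H$ on $B_d(x_0)\subset B_2$. Suppose that
\[
E=\{x\in\overline B_d(x_0):h_{2M}(x)\geq\theta_0H\}
\]
is covered by finitely many balls $B_{r_l}(x_l)$ with $x_l\in E$ and $\sum r_l^2\leq c_1d^2$. Then $h_{2M}(x_0)\leq3\theta_0H$.
\end{lem}
\begin{proof}
We use Lemma \ref{L-key} with $\kappa=1$ and $\theta=\theta_0$. Consider the smooth plurisubharmonic function
\[
\chi(x)=\sum_lr_l^2\log\frac{r_l^2+|x-x_l|^2}{5d^2}.
\]
It is nonpositive on $\overline B_d(x_0)$. The least eigenvalue of the complex Hessian of the $l$-th term is $r_l^4(r_l^2+|x-x_l|^2)^{-2}$, so $(\chi_{i\bar j})\geq\frac14\Id$ on $E$.

We have no useful lower bound for $\chi(x_0)$. As in Cartan's lemma, we find one on a sphere instead. On $\p B_\varrho(x_0)$,
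\[
-\chi\leq\sum_lr_l^2\log\frac{5d^2}{(\varrho-|x_l-x_0|)^2}.
\]
The mean of the right side over $\varrho\in(0,d/2)$ is at most $C\sum r_l^2$. We fix $\varrho\in(0,d/2)$ such that $-\chi\leq Cc_1d^2$ on $\p B_\varrho(x_0)$.

Let $y\in\p B_\varrho(x_0)$. On $\overline B_{d/2}(y)\subset B_d(x_0)$ put
\[
\phi(x)=\frac{4H}{d^2}\big(|x-y|^2-4\chi(x)\big)\geq0 .
\]
Then $\phi\geq H\geq G$ on $\p B_{d/2}(y)$, and $(\phi_{i\bar j})\leq0$ on $E$. By Lemma \ref{L-key}, the maximum of $G-\phi$ is attained on the boundary or at a point outside $E$. At such a point $G\leq2\theta_0H$. Hence, if $c_1$ is small,
\[
G(y)\leq2\theta_0H+\phi(y)\leq2\theta_0H+16Cc_1H\leq3\theta_0H .
\]
Now apply Lemma \ref{L-key} with $\phi=0$. The maximum of $G$ over $\overline B_\varrho(x_0)$ is attained on the boundary or at a zero of $h_{2M}$. In either case it is at most $3\theta_0H$, and $h_{2M}\leq G$.
\end{proof}

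The required covering comes from the tail of $\Delta u$. Let $q=n-\frac12$, so that $n-1<q<P$. When $\Delta u$ is a function, put
\[
\mu(M)=M^{P-q}\int_{B_3}(\Delta u-M)_+^q .
\]

\begin{lem}\label{L-cover}
Let $M\geq M_*$ and $t>0$. Every compact set $E\subset\{x\in\overline B_2:h_{2M}(x)\geq t\}$ is covered by finitely many balls, centered in $E$, whose radii satisfy
\[
\sum r_l^2\leq C\mu(M)\,(tM^{n-1})^{1-n}.
\]
\end{lem}
\begin{proof}
Put $\nu=(n-1)/q<1$ and $\sigma_0=t/M$. For $x\in E$ there is $s\in(0,1)$ with
\[
D(x,s)\geq2Ms+t\geq Ms+M\sigma_0^\nu s^{1-\nu}.
\]
Since $D(x,0)=0$, the mean value theorem gives $\sigma\in(0,s)$ with
\[
\p_sD(x,\sigma)\geq M+(1-\nu)M(\sigma_0/\sigma)^\nu .
\]
By \eqref{E-id}, it follows that $(\Delta u-M)_+*\rho^1_\sigma(x)\geq(1-\nu)M(\sigma_0/\sigma)^\nu$. We raise this to the power $q$ and use Jensen's inequality, $\rho^1_\sigma\leq C\sigma^{-n}$ and $\nu q=n-1$. The result is
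\[
\sigma\leq CM^{-q}\sigma_0^{1-n}\int_{B_{\sqrt\sigma}(x)}(\Delta u-M)_+^q .
\]
Finitely many of the balls $B_{\sqrt\sigma}(x)$ cover $E$. Choose among them a disjoint subfamily whose triples cover $E$, and sum over it. The lemma follows because
\[
M^{-q}\sigma_0^{1-n}=M^{P-q}(tM^{n-1})^{1-n}.\qedhere
\]
\end{proof}

\subsection{Iteration}
Let $\ve_0=\ve_0(n)\in(0,1)$ be small; it is fixed in the next proof. We call a level $M\geq M_*$ \emph{good} if
\[
h_M\leq\ve_0M^{1-n}\quad\text{on }B_{3/2}.
\]

\begin{prop}\label{P-good}
Let $M\geq M_*$ and $M_k=2^kM$.
\begin{enumerate}
\item[(a)] Suppose that $\Delta u$ is a function, and that an integer $m\geq1$ satisfies
\[
\ve_04^m\geq M_*M^{n-1},\qquad\mu(M_k)\leq\ve_0^n2^{m-k}\quad(0\leq k<m).
\]
Then $M_m$ is good.
\item[(b)] If $M$ is good, then $h_{M_k}\leq\ve_04^{-k}M_k^{1-n}$ on $B_1$ for all $k\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
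(a) Put $H_k=\ve_04^{m-k}M_k^{1-n}$. Then $H_{k+1}=3\theta_0H_k$, and $h_{M_0}\leq M_*\leq H_0$ on $B_2$. By Lemma \ref{L-cover}, for $k<m$ each compact subset of $\{h_{M_{k+1}}\geq\theta_0H_k\}$ has a covering with
\[
\sum r_l^2\leq C\ve_0^n2^{m-k}(\ve_04^{m-k})^{1-n}\leq C\ve_02^{k-m}=:c_1d_k^2 .
\]
By Lemma \ref{L-content}, if $h_{M_k}\leq H_k$ on $B_r$ with $r\leq 2$, then $h_{M_{k+1}}\leq H_{k+1}$ on $B_{r-d_k}$. We have $\sum_{k<m}d_k\leq C\sqrt{\ve_0}\leq1/2$ if $\ve_0$ is small. So $h_{M_m}\leq H_m=\ve_0M_m^{1-n}$ on $B_{3/2}$.

(b) Now put $H_k=\ve_04^{-k}M_k^{1-n}$ and $d_k^2=\ve_04^{-k}/(c_0\theta_0)$. Apply Lemma \ref{L-height} with $\kappa=1$ and $\theta=\theta_0$. If $h_{M_k}\leq H_k$ on $B_r$, then $h_{M_{k+1}}\leq\theta_0H_k\leq H_{k+1}$ on $B_{r-d_k}$. Again $\sum d_k\leq1/2$ if $\ve_0$ is small.
\end{proof}

A single good level gives both of our estimates.

\begin{prop}\label{P-Lp}
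For $1<p<\infty$ there is $\ve=\ve(n,p)\in(0,c_0\theta_0]$ such that, if $\osc_{B_4}F\leq\ve$ and $M$ is good, then $\|\Delta u\|_{L^p(B_{1/2})}\leq C(n,p)M$.
\end{prop}
\begin{proof}
Let $M_k=2^kM$, $H_k=\ve_04^{-k}M_k^{1-n}$, $r_k=\frac12+2^{-1-k/2}$, and
\[
O_k=\{x\in B_{r_k}:h_{M_k}(x)>0\}.
\]
As in \cite{Caf}, we prove that these sets decay geometrically in measure.

Fix $k$. Choose a smooth $\phi\geq0$ that vanishes on $B_{r_{k+1}}$, equals $2H_k$ near $\p B_{r_k}$, and satisfies $|D^2\phi|\leq C2^kH_k\leq C2^{-k}M_k^{1-n}$. Put
\[
G=\tfrac12(h_{M_k}+h_{M_{k+1}}),\qquad w=u+G-\phi,\qquad W=\{x\in B_{r_k}:w>u\}.
\]
Then $O_{k+1}\subset W\subset O_k$. By Proposition \ref{P-good}(b), $W\subset\subset B_{r_k}$, so $w=u$ on $\p W$.

Let $a=\inf_{B_4}F$. We claim that for $k\geq k_0(n,\ve)$ the function $w$ is plurisubharmonic in $W$, and that
\begin{equation}\label{E-sub}
\MA(w)\geq e^{a-\ve}dV\ \text{ in }W,\qquad\MA(w)\geq e^{a+c_0/2}dV\ \text{ in }O_{k+1}.
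\end{equation}
We check this using (P2). Let $\Psi\in C^2$ touch $w$ from above at $x\in W$.

If $h_{M_{k+1}}(x)>0$, then for large $k$ Lemma \ref{L-key} applies with $\kappa=1$ and $\theta=1/2$. It gives $(\Psi_{i\bar j}(x))\geq(\Phi_{i\bar j}(x))>0$ and $\log\det(\Psi_{i\bar j}(x))\geq a+c_0/2$.

Otherwise $h_{M_{k+1}}(x)=0<h_{M_k}(x)$. Let $s$ be a maximizer for $h_{M_k}(x)$. Then $2\Psi-U(\cdot,s)+M_ks+2\phi$ touches $u$ from above at $x$. Its complex Hessian $X$ at $x$ is therefore positive with $\log\det X\geq a$, and
\[
(\Psi_{i\bar j}(x))=\tfrac12X+\tfrac12\big(A^0(x,s)-2(\phi_{i\bar j}(x))\big).
\]
By \eqref{E-trace}, $A^0(x,s)\geq e^{-1}(NM_k)^{1-n}\Id$. So the matrix in the last parentheses is at least $(1-C2^{-k})A^0(x,s)$. For large $k$ it is positive with $\log\det\geq a-\ve$. Concavity of $\log\det$ completes the proof of \eqref{E-sub}.

Now (P1) on $W$ gives
\[
e^{a+c_0/2}|O_{k+1}|+e^{a-\ve}|W\setminus O_{k+1}|\leq\int_W\MA(u)\leq e^{a+\ve}|W| .
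\]
Hence $(e^{c_0/2}-1)|O_{k+1}|\leq(e^\ve-e^{-\ve})|O_k|$. We choose $\ve$ so that $|O_{k+1}|\leq2^{-p-1}|O_k|$ for $k\geq k_0$. Then
\[
\int_{B_{1/2}}V^p\leq M_{k_0}^p|B_{1/2}|+\sum_{k\geq k_0}M_{k+1}^p|O_k|\leq C(n,p)M^p,
\]
and \eqref{E-V} finishes the proof.
\end{proof}

\begin{prop}\label{P-sup}
Let $\omega_F$ be the least nondecreasing modulus of continuity of $F$ on $B_4$, and suppose that $\int_0^1\sqrt{\omega_F(r)}\,\frac{dr}r\leq K$. If $M$ is good, then $\Delta u\leq C(n,K)M$ in $B_{1/2}$.
\end{prop}
\begin{proof}
Put
\[
\kappa_k=\max\Big\{2^{-k/4},\ \big(2\omega_F(2^{1-k/4})/c_0\big)^{1/2}\Big\},\qquad k\geq0 .
\]
By \eqref{E-standing}, $\kappa_k\leq1$. Also $\sum\kappa_k\leq C(1+K)$, so $\Pi=\prod(1+\kappa_k)\leq C(n,K)$.

Let $\eta\in(0,1/2]$. By Proposition \ref{P-good}(b) there is a level $M_0$ with $M\leq M_0\leq C(n,\eta)M$ and $h_{M_0}\leq\eta M_0^{1-n}$ on $B_1$. Define
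\[
M_{k+1}=(1+\kappa_k)M_k,\qquad H_k=2^{-k}\eta M_0^{1-n},\qquad d_k^2=\frac{2H_kM_k^{n-1}}{c_0\kappa_k^2}\leq\frac{2\eta\,\Pi^{n-1}}{c_0}2^{-k/2}.
\]
Fix $\eta=\eta(n,K)$ such that $\sum d_k\leq1/2$, and let $r_k=1-\sum_{j<k}d_j$.

We show by induction that $h_{M_k}\leq H_k$ on $B_{r_k}$. Suppose this is known up to the index $k$. Let $x\in B_{r_k}$, and let $s$ be a maximizer for $h_{M_k}(x)$. Then $s\leq2^{-k/2}$. This is clear for $k=0$, and for $k\geq1$ it follows from \eqref{E-mono} and $M_0\geq1$:
\[
s\leq\frac{H_{k-1}}{\kappa_{k-1}M_{k-1}}\leq\eta\,2^{-3(k-1)/4}\leq2^{-k/2}.
\]
The oscillation of $F$ on $B_{\sqrt s}(x)$ is therefore at most $\omega_F(2^{1-k/4})\leq c_0\kappa_k^2/2$. Lemma \ref{L-height}, with $\theta=1/2$ and $\kappa=\kappa_k$, gives $h_{M_{k+1}}\leq H_{k+1}$ on $B_{r_{k+1}}$.

Letting $k\to\infty$, we obtain $h_{\Pi M_0}=0$ on $B_{1/2}$. That is, $V\leq\Pi M_0$ there, and \eqref{E-V} applies.
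\end{proof}

\subsection{Proofs of the theorems}\label{S-proofs}
\begin{proof}[Proof of Theorem \ref{T-1}]
The Calder\'on-Zygmund estimate gives $u\in W^{2,P}_{loc}$. Since $P\geq n$, Lemma \ref{L-cont} shows that $u$ is a generalized solution. Given $x_0\in\Omega'$, replace $u$ by $e^{-F(x_0)/n}R^{-2}u(x_0+Rx)$, where $R\leq 1$ is small in terms of the allowed data. We may then assume that $u$ is defined on $B_4$ and that $|F|\leq1$. We may also assume that $\osc F\leq\ve(n,p)$ in case (a), and that \eqref{E-standing} holds in case (b). The integral $J=\int_{B_4}(\Delta u)^P$ is at most a controlled multiple of the original one. By Propositions \ref{P-Lp} and \ref{P-sup}, parts (a) and (b) follow once we find a good level $M\leq Ce^{CJ}$.

We first bound $M_*$. Write $D_1=D(\cdot,1)$. By \eqref{E-id},
\[
D_1=\frac1N\int_0^1\Delta u*\rho^1_s\,ds,\qquad\Delta D_1=\Delta u*\rho^0_1-\Delta u .
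\]
Both functions have norm at most $CJ^{1/P}$ in $L^n(B_3)$. Hence $\|D_1\|_{W^{2,n}(B_{5/2})}\leq CJ^{1/P}$. Fubini's theorem and Sobolev embedding on spheres give $\varrho\in(2,5/2)$ such that $D_1\leq CJ^{1/P}$ on $\p B_\varrho$. The complex Hessian of $U(\cdot,1)+2|x|^2$ has determinant at least $2^n>e^F$. So by (P3), $D_1+2|x|^2$ has no local maximum in $B_\varrho$. It follows that
\[
M_*\leq C(1+J^{1/P}).
\]

Let $\mu_k=\mu(2^kM_*)$. Since $q<P$,
\[
\sum_{k\geq0}\mu_k\leq\int_{B_3}(\Delta u)^q\sum_{k:\,2^kM_*<\Delta u}(2^kM_*)^{P-q}\leq CJ .
\]
The numbers $b_m=\sum_{k<m}2^{k-m}\mu_k$ therefore satisfy $\sum_{m\geq1}b_m\leq CJ$. Let $m_0\geq1$ be the least integer with $\ve_04^{m_0}\geq M_*^n$. There is an integer $m$ with
\[
m_0\leq m\leq m_0+1+C\ve_0^{-n}J,\qquad b_m\leq\ve_0^n .
\]
By Proposition \ref{P-good}(a), the level $M=2^mM_*$ is good, and $M\leq CM_*^{1+n/2}e^{CJ}\leq Ce^{CJ}$. This proves (a) and (b).

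For (c) we use a theorem of Y. Wang \cite{Wang}: a generalized solution with $F\in C^\alpha$ and bounded Laplacian is locally $C^{2,\alpha}$. By (b) it applies to $u$. The difference quotients of $u$ then solve linear equations that are locally uniformly elliptic with $C^\alpha$ coefficients, and whose right sides are the difference quotients of $F$. The $L^p$ and Schauder estimates \cite{GT} give the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2}]
Take $2\delta\leq\ve(n,P)$. By Proposition \ref{P-Lp} and Lemma \ref{L-cont}, it is enough to find a good level.

In case (i), for all large $M$ and for small $\delta$,
\[
\mu(M)\leq qM^{P-q}\int_M^\infty t^{q-1}\,\delta t^{-P}dt=\frac{q\delta}{P-q}\leq\ve_0^n .
\]
Proposition \ref{P-good}(a) applies with such an $M$ and any sufficiently large $m$.

In case (ii), spherical means of $u$ increase with the radius. So there is $s_0\in(0,1)$ such that $D(x,s)\leq\delta s^{1-1/n}$ for $x\in B_2$ and $s\leq s_0$. If $M\geq M_*/s_0$, then $D(x,s)-Ms<0$ for $s>s_0$. Hence
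\[
h_M\leq\sup_{s\geq0}\big(\delta s^{1-1/n}-Ms\big)\leq\delta^nM^{1-n}\quad\text{on }B_2,
\]
and $M$ is good provided $\delta^n\leq\ve_0$.
\end{proof}

\section{Pogorelov-type examples}
\begin{proof}[Proof of Theorem \ref{T-3}]
Let
\[
k(z_1)=\frac2{n-1}\log\Big(1+\frac{n-1}2|z_1|^2\Big),\qquad t=e^{k(z_1)}|z'|^2 .
\]
Then $k_{1\bar1}=e^{-(n-1)k}$. For $t\geq0$ let $w=w_\ve(t)$ be the positive root of
\begin{equation}\label{E-w}
w^{n-1}\Big(\ve+\frac{n-1}n\,tw\Big)=1 .
\end{equation}
By the implicit function theorem $w_\ve$ is smooth and decreasing on $[0,\infty)$. Moreover
\begin{equation}\label{E-wbound}
w_\ve(0)=\ve^{-1/(n-1)},\qquad w_\ve(t)\leq w_0(t):=\Big(\frac n{(n-1)t}\Big)^{1/n}.
\end{equation}
Define the smooth function
\[
u^\ve=\ve k+\int_0^tw_\ve(\tau)\,d\tau\quad\text{on }\C^n .
\]

Put $y=tw$. Then \eqref{E-w} reads $\ve y^{n-1}+\frac{n-1}ny^n=t^{n-1}$, and so
\[
(\ve+y)\,y^{n-2}\,y'=t^{n-2}.
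\]
In particular $y'>0$. Where $z'\neq0$ we have
\[
\p\bar\p u^\ve=(\ve+y)\,\p\bar\p k+y\,\p\bar\p\log|z'|^2+ty'\,\p\log t\wedge\bar\p\log t .
\]
The three terms correspond to nonnegative Hermitian forms of ranks $1$, $n-2$ and $1$. Taking the top exterior power gives
\[
\det(u^\ve_{i\bar j})=(\ve+y)k_{1\bar1}\Big(\frac y{|z'|^2}\Big)^{n-2}\frac{ty'}{|z'|^2}
=k_{1\bar1}e^{(n-1)k}\,\frac{(\ve+y)y^{n-2}y'}{t^{n-2}}=1 .
\]
By continuity, $u^\ve$ is a plurisubharmonic solution on all of $\C^n$.

At the origin, $\Delta u^\ve=\ve+(n-1)w_\ve(0)\geq\ve^{-1/(n-1)}$. Since $w_\ve'\leq0$, we have $\Delta u^\ve\leq\ve\Delta k+w_\ve\Delta t\leq C(1+w_\ve)$ in $B_1$. Using \eqref{E-wbound} and $t\geq|z'|^2$, we get
\[
\int_{B_1}(\Delta u^\ve)^P\leq C+C\int_{\{z'\in\C^{n-1}:\,|z'|<1\}}\min\big\{\ve^{-n},|z'|^{-2(n-1)}\big\}\leq C\log\frac1\ve .
\]

Finally, $w_\ve$ increases to the locally integrable function $w_0$ as $\ve$ decreases to $0$. Hence $u^\ve$ converges locally uniformly to
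\[
\int_0^tw_0(\tau)\,d\tau=\Big(\frac n{n-1}\Big)^{1+1/n}t^{1-1/n}=u^0 .
\]
The operator $\MA$ is continuous under locally uniform convergence \cite{BT76}, so $u^0$ is a generalized solution of $\det(u_{i\bar j})=1$.
\end{proof}

\end{document}
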